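# The Beilinson–Hodge conjecture over ℂ is false in every degree at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Beilinson–Hodge conjecture asserts that, for every smooth complex variety $U$, each Hodge class in $H^m(U,\mathbb Q(m))$ comes from $CH^m(U,m)\otimes\mathbb Q$. We disprove it for every $m\ge2$. This decides Beilinson's original conjecture over $\mathbb C$ in all bidegrees except those of the classical Hodge conjecture. For $m\geq 3$, the counterexamples form a basis of the Zariski topology of every smooth variety of dimension at least $m$. Over $\overline{\mathbb Q}$, we prove that Beilinson's conjecture is equivalent to the Hodge conjecture together with the Bloch–Beilinson injectivity conjecture for all higher Chow groups. Finally, we show that the version at the generic point follows from the standard conjectures on mixed motives.

## 1. Introduction

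Varieties are irreducible and quasi-projective. Let $k\subset\mathbb C$ be algebraically closed and let $U$ be a smooth $k$-variety. There is a cycle map
$$
\mathrm{cl}_{r,m}\colon CH^r(U,m)_{\mathbb Q}\longrightarrow \operatorname{Hom}_{\rm MHS}\big(\mathbb Q,\,H^{2r-m}(U(\mathbb C),\mathbb Q(r))\big).
$$
Call a Hodge class *motivic* if it lies in the image. Write $\mathrm{BH}_k(r,m)$ for the statement that $\mathrm{cl}_{r,m}$ is surjective for all $U$. The case $m=0$ is the Hodge conjecture.

### What was known

Beilinson [Be1] conjectured $\mathrm{BH}_{\mathbb C}(r,m)$ for all $r,m$. It holds for $r<m$, where the target vanishes, and for $(r,m)=(1,1)$, by Abel's theorem. Counterexamples were found by Jannsen [Ja, 9.11] for $m=1$, by Kerr and Lewis [KL, Example 3.9] for $(3,2)$, and by de Jeu and Lewis [dJL, Theorem 5.1] for all $r>m>0$. Three forms of the conjecture survived.

**(I) The diagonal form** is $\mathrm{BH}_{\mathbb C}(m,m)$. This is the statement now called the *Beilinson–Hodge conjecture* [AS, Conjecture 0-1], [AK1], [Ch]. De Jeu and Lewis list it as the only open case over $\mathbb C$ besides the Hodge conjecture. It was proved for:

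- very general open complete intersections of large degree, by Asakura and S. Saito [AS];
- semiabelian varieties and products of curves, by Arapura and Kumar [AK1];
- $m=2$, when a smooth compactification has $CH_0\otimes\mathbb Q=\mathbb Q$, by Chatzistamatiou [Ch].

**(II) The arithmetic form** is $\mathrm{BH}_{\overline{\mathbb Q}}(r,m)$ for all $r,m$ [KL, Conjecture 3.6]. Let (BB) be the Bloch–Beilinson conjecture that the regulator to absolute Hodge cohomology is injective on every $CH^r(X,m)_{\mathbb Q}$, for $X$ smooth projective over $\overline{\mathbb Q}$ [KL, Conjecture 3.4]. M. Saito [Sa] proved that (BB) and the Hodge conjecture over $\overline{\mathbb Q}$ imply (II); see also [KL, Proposition 3.7]. Jannsen [Ja, §9] showed that (II) implies the case $m=0$ of (BB).

**(III) The generic form** says that every Hodge class on a smooth complex variety becomes motivic on some dense open subset [KaL], [dJL, Conjecture 1.2].

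### Results

**Theorem A.**

1. *Let $c\in\mathbb C$ be transcendental, and let $S$ be the smooth affine surface*
$$S=\{(x,y,t)\in\mathbb C^3:\ y^2=x^3-x+1,\quad y\neq tx+c\}.$$
*The Hodge classes in $H^2(S,\mathbb Q(2))$ form a line, spanned by $dx\wedge dt/(y-tx-c)$. The map $\mathrm{cl}_{2,2}$ on $S$ is zero.*
2. *If $k\ne\overline{\mathbb Q}$, then $\mathrm{BH}_k(r,m)$ is false for all $r\ge m\ge2$. In particular, (I) is false for every $m\ge 2$.*
3. *Let $K$ be a finitely generated field that is neither finite nor global, and let $\ell\neq\operatorname{char}K$. For each $m\ge2$ there is a smooth affine $U/K$ such that*
$$CH^m(U,m)\otimes\mathbb Q_\ell\to H^m(U_{\overline K},\mathbb Q_\ell(m))^{\operatorname{Gal}_K}$$
*is not surjective.*

Part 3 concerns the Tate analogue of (I); compare [AK2]. Part 2 and the earlier results give a complete answer over $\mathbb C$ for $m\ge1$.

**Corollary.** *For $m\ge1$, the statement $\mathrm{BH}_{\mathbb C}(r,m)$ holds if and only if $r<m$ or $(r,m)=(1,1)$.*

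The failure is not confined to special varieties.

**Theorem B.** *Let $V$ be a smooth complex variety of dimension $d\ge m\ge2$. If $m=2$, assume that a smooth compactification $X$ of $V$ has $H^1(X,\mathbb Q)\ne0$. Then the affine open subsets of $V$ on which $\mathrm{cl}_{m,m}$ is not surjective form a basis of the Zariski topology.*

The hypothesis for $m=2$ cannot be dropped, by [Ch]. When $H^1(X,\mathbb Q)=0$, Chatzistamatiou shows that the conjecture for $m=2$ holds on all open subsets of $X$ if and only if it holds at the generic point. He asks what happens when $H^1(X,\mathbb Q)\neq0$. Theorem B answers this.

The next theorem gives the converse of M. Saito's theorem.

**Theorem C.**

1. *$\mathrm{BH}_k(r+m,m+1)$ implies that the regulator is injective on $CH^r(X,m)_{\mathbb Q}$ for every smooth $k$-variety $X$. Hence (II) is equivalent to the conjunction of (BB) and the Hodge conjecture over $\overline{\mathbb Q}$.*
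2. *$\mathrm{BH}_k(2,2)$ holds if and only if the regulator is injective on $CH^2(X,1)_{\mathbb Q}$ for every smooth projective $X/k$.*

For a projective curve $C$, the regulator on $CH^2(C,1)=SK_1(C)$ is the norm map. So $\mathrm{BH}_{\overline{\mathbb Q}}(2,2)$ already implies Bloch's conjecture [Bl1] that the kernel of the norm on $SK_1(C)$ is torsion for curves over number fields. The analogue of part 2 relating the generic point to *indecomposable* cycles was known [dJL], [Ch].

Theorems A–C are unconditional. Our last result is conditional on the following hypothesis.

> **(MM)** $DM_{gm}(\mathbb C,\mathbb Q)$ has a bounded t-structure for which the Hodge realization is t-exact and is fully faithful on the heart.

This combines the motivic t-structure conjecture [Be3] with the Hodge conjecture for mixed motives; compare Nori's conjecture [Ar, 7.1.1].

**Theorem D.** *(MM) implies (III) in all bidegrees.*

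Thus the usual motivic conjectures do predict the generic form, although the diagonal form is false on arbitrarily small open sets. Forms (II) and (III) themselves remain open.

The earlier counterexamples rest on the Mumford–Roitman theorem on zero-cycles. Ours use a decomposable higher cycle $a\cdot L$, where $a$ is a transcendental constant and $L\in\operatorname{Pic}^0$. Such cycles have zero regulator and are detected by a residue in the parameter $a$, as in [KL, Theorem 5.1]. We move $a\cdot L$ onto a divisor whose components do not span $L$ in the Picard group. The complement of that divisor then carries a Hodge class that is not motivic.

## 2. Preliminaries

We work in Voevodsky's category $DM_{gm}(k,\mathbb Q)$ [MVW]. For $k\subset \mathbb C$ we use the covariant Hodge realization $R$, a triangulated tensor functor to $D^b(\mathrm{MHS})$ [Hu]. For a motive $M$, put
$$
H^{i,r}(M)=\operatorname{Hom}(M,\mathbb Q(r)[i]),\qquad H^{i,r}_{\mathcal H}(M)=\operatorname{Hom}(RM,\mathbb Q(r)[i]).
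$$
Let $\mathrm{Hdg}^{i,r}(M)$ be the space of Hodge classes in the Betti cohomology $H^i(M)(r)$. Since $\operatorname{Ext}^2_{\rm MHS}=0$, there is an exact sequence
$$
0\to \operatorname{Ext}^1_{\rm MHS}(\mathbb Q,H^{i-1}(M)(r))\to H^{i,r}_{\mathcal H}(M)\to \mathrm{Hdg}^{i,r}(M)\to0. \tag{2.1}
$$
The functor $R$ gives the regulator $\rho\colon H^{i,r}\to H^{i,r}_{\mathcal H}$ and the cycle map $\mathrm{cl}\colon H^{i,r}\to\mathrm{Hdg}^{i,r}$. Both commute with products and with localization and Gysin sequences. For smooth $X$ we have $H^{i,r}(X)=CH^r(X,2r-i)_{\mathbb Q}$. A subscript $Y$ denotes supports in $Y$.

We use three standard facts.

**(F1) Summands.** Suppose $M(a)[b]$ is a direct summand of $M'$. If $\mathrm{cl}$ is surjective on $H^{i+b,r+a}(M')$, then it is surjective on $H^{i,r}(M)$.

**(F2) Abel's theorem.** For smooth $X$ we have $H^{1,1}(X)=\mathcal O(X)^*_{\mathbb Q}$. The map $d\log$ identifies $(\mathcal O(X)^*/k^*)_{\mathbb Q}$ with $\mathrm{Hdg}^{1,1}(X)$.

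**(F3) The Gersten complex.** Let $Y\subsetneq X$ be closed, with $X$ smooth. Then $H^{3,2}_Y(X)$ is the group of *cocycles*
$$\beta=\sum_j(Y_j,h_j),\qquad h_j\in k(Y_j)^*_{\mathbb Q},\qquad\sum_j\operatorname{div}h_j=0,$$
where the $Y_j$ are the divisorial components of $Y$. The group $H^{3,2}(X)$ consists of all cocycles modulo tame symbols of elements of $K_2(k(X))_{\mathbb Q}$. We write $[\beta]$ for the class of $\beta$. For a constant $a$, the class of $(Y_j,a)$ is the product $a\cdot[Y_j]$.

Our convention is that the tame symbol of $\{g,f\}$ along $D$ is $f|_D$ when $v_D(g)=1$ and $v_D(f)=0$.

**Lemma 2.1.** *If $L\in\operatorname{Pic}(X)_{\mathbb Q}$ is homologically trivial and $a\in\mathbb C^*_{\mathbb Q}$, then $a\cdot\rho(L)=0$ in $H^{3,2}_{\mathcal H}(X)$.*

*Proof.* By (2.1), $\rho(L)$ comes from $\operatorname{Ext}^1(\mathbb Q,H^1(X)(1))$. Also $a\in \operatorname{Ext}^1(\mathbb Q,\mathbb Q(1))$. Their product comes from $\operatorname{Ext}^2(\mathbb Q,H^1(X)(2))=0$. ∎

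**Lemma 2.2.** *Let $k_0\subset k$ be algebraically closed fields of any characteristic, and let $X$ be a smooth $k_0$-variety. Let $L,L_1,\dots,L_n\in \operatorname{Pic}(X)_{\mathbb Q}$, with $L$ outside the span of the $L_j$. If $a\in k\setminus k_0$, then*
$$a\cdot L\ne\sum_j a_j\cdot L_j\quad\text{in }H^{3,2}(X_k)$$
*for all $a_j\in k^*_{\mathbb Q}$.*

*Proof.* An equality would already hold over a finitely generated subfield $k_0(B)$, with $B$ normal and projective. The nonconstant function $a$ vanishes along some prime divisor $T\subset B$. Both $B$ and $T$ are smooth at the generic point of $T$, so there is a residue map
$$H^{3,2}(X_{k_0(B)})\to \operatorname{Pic}(X_{k_0(T)})_{\mathbb Q}.$$
Residues are linear over the motivic cohomology of $X$ and equal $v_T$ on $k_0(B)^*$. Hence $v_T(a)L=\sum v_T(a_j)L_j$ over $k_0(T)$. Spread this relation over an open subset of $T$ and restrict it to a $k_0$-point. Since $v_T(a)\ne0$, this contradicts the hypothesis on $L$. ∎

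## 3. Proof of Theorem A

Let $k_0\subset k$ be algebraically closed fields of any characteristic. Let $E/k_0$ be an elliptic curve in Weierstrass form, with origin $O$ and a point $P=(0,p)$ of infinite order. Then $-P=(0,p')$ with $p'\ne p$. Choose $c\in k\setminus k_0$ and define, over $k$,
$$
W=(E\setminus\{O\})\times\mathbb A^1_t,\qquad f=y-tx-c,\qquad D=\{f=0\},\qquad S=W\setminus D .
$$

The divisor of $x$ on $W$ is $F+F'$, where $F$ and $F'$ are the fibres over $P$ and $-P$. On these fibres $f$ takes the nonzero constant values $p-c$ and $p'-c$. So $x$ is a unit on $D$, and solving for $t$ gives
$$D\cong E\setminus\{O,P,-P\}.$$
A divisor $n(P)+n'(-P)-(n+n')(O)$ is principal only if $n=n'$, because $P$ has infinite order. Therefore
$$
\mathcal O(D)^*=k^*\cdot x^{\mathbb Z}. \tag{3.1}
$$

**Proposition 3.1.** *For every $\xi\in H^{2,2}(S)$, the residue $\partial\xi\in\mathcal O(D)^*_{\mathbb Q}$ is constant.*

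*Proof.* Suppose not. By (3.1) we may rescale $\xi$ so that $\partial\xi=bx$ with $b\in k^*_{\mathbb Q}$. The localization sequence shows that the class of $(D,bx)$ in $H^{3,2}(W)$ is zero. Since $D$ is principal, $b\cdot[D]=0$. Hence $[(D,x)]=0$.

On the other hand, the tame symbol of $\{f,x\}$ on $W$ is
$$(D,x)-(F,p-c)-(F',p'-c).$$
Since $[F']=-[F]$ in $\operatorname{Pic}(W)$, this gives
$$
[(D,x)]=\frac{p-c}{p'-c}\cdot[F].
$$
The variety $W$ and the divisor $F$ are defined over $k_0$. Under $\operatorname{Pic}(W_{k_0})\cong E(k_0)$, the class $[F]$ is the nontorsion point $P$. The constant $(p-c)/(p'-c)$ is not in $k_0$, because $p\neq p'$. By Lemma 2.2 the right-hand side is nonzero, a contradiction. ∎

**Proof of part 1.** Take $k_0=\overline{\mathbb Q}$, the curve $y^2=x^3-x+1$, and $P=(0,1)$. Since $x(2P)=1/4$, the Nagell–Lutz theorem shows that $P$ has infinite order.

The surface $W$ has the cohomology of an affine curve, so $H^2(W)=H^3(W)=0$. The Gysin sequence therefore gives an isomorphism of mixed Hodge structures
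$$
\operatorname{Res}\colon H^2(S,\mathbb Q(2))\xrightarrow{\ \sim\ }H^1(D,\mathbb Q(1)). \tag{3.2}
$$
By (F2) and (3.1), $\mathrm{Hdg}^{2,2}(S)$ is the line spanned by the class with residue $d\log x$. This class is represented by the form
$$\frac{df}{f}\wedge\frac{dx}{x}=\frac{dx\wedge dt}{y-tx-c},$$
which is regular on $S$. By Proposition 3.1, every motivic class has zero residue in $H^1(D,\mathbb Q(1))$. So every motivic class is zero, by (3.2). ∎

**Proof of part 2.** The same argument works over any $k\neq\overline{\mathbb Q}$, with $c\in k$ transcendental. The motive of
$$S\times\mathbb G_m^{\,m-2}\times\mathbb P^{r-m}$$
has $M(S)(r-2)[2r-m-2]$ as a direct summand. Now apply (F1). ∎

**Proof of part 3.** The field $K$ contains a subfield $K_0$, equal to $\mathbb Q$ or a rational function field $\mathbb F_q(s)$, and an element $c$ transcendental over $K_0$.

There is an elliptic curve over $K_0$ with a rational point $P$ of infinite order. Over $\mathbb Q$, use the curve above. Over $\mathbb F_q(s)$, twist a constant curve $E_0$ by the double cover $E_0\to E_0/\pm1=\mathbb P^1$; the identity of $E_0$ gives the point. Translate $x$ so that $x(P)=0$.

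Then $S$ is defined over $K$, and the $\ell$-adic version of (3.2) is a Galois-equivariant isomorphism. The Kummer class of $x$ is invariant, and it is nonzero because its residue at $P$ is $1$. By Proposition 3.1, applied to $\overline K_0\subset\overline K$, every motivic class is zero. This proves the case $m=2$. For larger $m$, multiply by $\mathbb G_m^{\,m-2}$. ∎

The Hodge class in part 1 becomes the class of $\{f,x\}$ after removing $x=0$. So the example is consistent with (III).

## 4. Proof of Theorem B

We may assume that $V$ is affine. Given a point $z\in V$, we must find an affine open counterexample containing $z$.

### The case $m\ge3$

The open set $T=\{y-tx-c\ne0\}\subset\mathbb A^3$ is isomorphic to $\mathbb A^2\times\mathbb G_m$. It contains the surface $S$ of Theorem A as a smooth closed divisor. Since $H^3(T)=H^4(T)=0$, the residue is an isomorphism
$$H^3(T\setminus S,\mathbb Q(3))\cong H^2(S,\mathbb Q(2)).$$
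The residue of a motivic class is motivic. So $\mathrm{cl}_{3,3}$ is not surjective on $T\setminus S$, which is the complement of a quintic surface in $\mathbb A^3$. By (F1), $\mathrm{cl}_{m,m}$ is not surjective on the affine open set
$$U_0=(T\setminus S)\times\mathbb G_m^{\,m-3}\times\mathbb A^{d-m}\subset\mathbb A^d .$$

Choose a finite surjection $\pi\colon V\to\mathbb A^d$. After a translation we may assume $\pi(z)\in U_0$. Then $U=\pi^{-1}(U_0)$ is affine and contains $z$. By transfer, $M(U_0)$ is a direct summand of $M(U)$, and (F1) finishes this case.

### The case $m=2$

The next two statements hold over any algebraically closed $k\subset\mathbb C$.

**Lemma 4.1.** *Let $X$ be smooth and let $\beta$ be a cocycle supported on a divisor $Y$, with $\rho[\beta]=0$. There is a class $\omega\in\mathrm{Hdg}^{2,2}(X\setminus Y)$ with the following property. If $\omega$ is motivic on a dense open set $U\subset X\setminus Y$, then*
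$$[\beta]=\sum_j a_j\cdot[Y_j],\qquad a_j\in k^*_{\mathbb Q},$$
*where the $Y_j$ are the divisorial components of $X\setminus U$.*

*Proof.* The class $\rho(\beta)\in H^{3,2}_{\mathcal H,Y}(X)$ maps to zero in $H^{3,2}_{\mathcal H}(X)$. So it is the boundary of a class in $H^{2,2}_{\mathcal H}(X\setminus Y)$. Let $\omega$ be the associated Hodge class; then $\partial\omega=\mathrm{cl}(\beta)$.

Suppose $\omega|_U=\mathrm{cl}(\xi)$. The cocycle $\beta-\partial\xi$ has zero class in Betti cohomology with supports in $X\setminus U$. By (F2), applied to a small open subset of each $Y_j$, its function on $Y_j$ is a constant $a_j$. Since $[\partial\xi]=0$, the lemma follows. ∎

**Proposition 4.2.** *Let $X$ be smooth projective of dimension at least $2$. Let $H$ be ample, $L\in\operatorname{Pic}^0(X)$, $a\in k^*$ and $z\in X(k)$. Then $a\cdot L$ is represented by a cocycle supported on $D_1\cup D_2$, where the $D_i$ are prime divisors that avoid $z$ and are linearly equivalent to a positive multiple of $H$.*

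*Proof.* Replace $H$ by a multiple so that $H\pm L$ are very ample. Choose distinct prime divisors $A\in|H+L|$ and $B\in|H-L|$ with $z\notin A$. Let $s_A,s_B$ be their equations, and consider the subspaces
$$\Lambda_A=s_A\cdot H^0(X,H-L),\qquad \Lambda_B=s_B\cdot H^0(X,H+L)$$
of $H^0(X,2H)$. The linear system $\Lambda_A+\Lambda_B$ has base locus $A\cap B$, of codimension two, and it defines an immersion on $X\setminus A$. By Bertini's theorem, its general member is a prime divisor that differs from $A$ and $B$ and avoids $z$.

Both $(u,v)\mapsto u+av$ and $(u,v)\mapsto u+v$ map $\Lambda_A\oplus\Lambda_B$ onto $\Lambda_A+\Lambda_B$. So, for general $(u,v)$, both
$$D_1=\{u+av=0\}\quad\text{and}\quad D_2=\{u+v=0\}$$
are such members. Put
$$f=\frac{u+av}{u+v},\qquad g=\frac{s_As_B}{u+v}.$$
Then $f|_A=a$, $f|_B=1$ and $\operatorname{div}g=A+B-D_2$. The tame symbol of $\{g,f\}$ is therefore $(A,a)-\beta_0$, where $\beta_0$ is a cocycle supported on $D_1\cup D_2$. The cocycle $\beta_0-\frac12(D_1,a)$ has class $a\cdot([A]-H)=a\cdot L$. ∎

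Now take $k=\mathbb C$, and let $X$ be a smooth projective compactification of $V$ with $H^1(X,\mathbb Q)\ne0$. Let $H$ be ample, and let $Y_1,\dots,Y_n$ be the divisorial components of $X\setminus V$.

The space $\operatorname{Pic}^0(X)_{\mathbb Q}$ has infinite dimension. So we can choose $L\in\operatorname{Pic}^0(X)$ outside the rational span of $H,[Y_1],\dots,[Y_n]$. Choose a countable algebraically closed field $k_0$ over which $X,H,L$ and the $Y_j$ are defined. Then choose $a\in\mathbb C\setminus k_0$.

Represent $a\cdot L$ as in Proposition 4.2. Its regulator vanishes by Lemma 2.1, so Lemma 4.1 gives a Hodge class on
$$U=V\setminus(D_1\cup D_2).$$
This set is affine and contains $z$. If the class were motivic, we would have
$$a\cdot L=b\cdot H+\sum_j a_j\cdot[Y_j]$$
for some $b,a_j\in\mathbb C^*_{\mathbb Q}$. This contradicts Lemma 2.2. ∎

## 5. Proof of Theorem C

### Part 1

Let $W$ be smooth. Let $B_i=\operatorname{div}(b_i)$, for $1\le i\le m$, be smooth divisors with normal crossings, cut out by regular functions $b_i$. They may be disconnected or empty. Put $B_I=\bigcap_{i\in I}B_i$, with $B_\emptyset=W$. The relative motive $M(W;B)$ is the total complex of the cube $I\mapsto[B_I]$.

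The following lemma realizes relative cohomology inside the cohomology of a smooth variety. Related affine models of motivic suspensions appear in [ADØ].

**Lemma 5.1.** *The motive $M(W;B)(m)[m]$ is a direct summand of the motive of the smooth variety*
$$\{u_1v_1=b_1,\ \dots,\ u_mv_m=b_m\}\subset W\times\mathbb A^{2m}.$$

*Proof.* Put $\widetilde W=\{uv=b_1\}\subset W\times\mathbb A^2$. It is smooth because $db_1\ne0$ along $B_1$. Consider the commutative square
$$
\begin{array}{ccc}
B_1\times\mathbb G_m&\longrightarrow&B_1\times\mathbb A^1\\
\downarrow&&\downarrow\\
W\times\mathbb G_m&\longrightarrow&\widetilde W .
\end{array}
$$
The bottom map is $(w,u)\mapsto(w,u,b_1(w)/u)$ and the right map is $(w,u)\mapsto(w,u,0)$.

Each row is the inclusion of the complement of the smooth divisor $u=0$. These divisors are $B_1$ in the top row and $B_1\times\mathbb A^1_v$ in the bottom row. The right map is transverse to the divisor. By naturality of the Gysin isomorphism, the induced map between the cones of the rows is
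$$M(B_1)(1)[2]\to M(B_1\times\mathbb A^1)(1)[2],$$
which is an isomorphism. So the morphism of complexes
$$\big[\,B_1\times\mathbb G_m\to (B_1\times\mathbb A^1)\oplus(W\times\mathbb G_m)\,\big]\longrightarrow[\widetilde W]$$
is an isomorphism of motives. Now project $B_1\times\mathbb A^1$ to $B_1$, and split $M(\mathbb G_m)=\mathbb Q\oplus\mathbb Q(1)[1]$ at the point $1$. This exhibits $[B_1\to W](1)[1]$ as a direct summand of $M(\widetilde W)$.

The same construction applies with $(W,B_1)$ replaced by $(B_I,B_I\cap B_1)$, for $I\subset\{2,\dots,m\}$. The morphisms of complexes and the splitting commute strictly with the inclusions among the $B_I$. Taking total complexes shows that $M(W;B)(1)[1]$ is a direct summand of $M(\widetilde W;\widetilde B_2,\dots,\widetilde B_m)$, where $\widetilde B_i$ is the preimage of $B_i$. These preimages are again smooth principal divisors with normal crossings. Induction on $m$ completes the proof. ∎

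We can now run Jannsen's argument for $m=0$ in relative cohomology. Let $X$ be smooth, and take $W=X\times\mathbb A^m$ and $b_i=t_i(1-t_i)$. Then $M(W;B)\cong M(X)[m]$, so
$$CH^r(X,m)_{\mathbb Q}\cong H^{2r,r}(W;B).$$
We use the standard description of this group by normalized cubical cycles ([Bl2], [Le]; see also [KL, §8.2]). Every element is the class of a codimension $r$ cycle on $W$ that meets all $B_I$ properly and restricts to zero on each $B_i$. In particular, every element $\alpha$ lifts to a class
$$\beta\in H^{2r,r}_Z(W;B),$$
where $Z\subset W$ is closed and $Z\cap B_I$ has codimension at least $r$ in $B_I$ for all $I$.

By purity, $H^{q,r}_{Z\cap B_I}(B_I)=0$ for $q<2r$. The spectral sequence of the cube then embeds $H^{2r,r}_Z(W;B)$ in $H^{2r,r}_Z(W)$. The latter space has a basis given by the codimension $r$ components of $Z$, and so does its Betti counterpart. Hence
$$
\mathrm{cl}\ \text{ is injective on }\ H^{2r,r}_Z(W;B). \tag{5.1}
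$$

Suppose $\rho(\alpha)=0$. Then $\rho(\beta)$ is the boundary of a class in $H^{2r-1,r}_{\mathcal H}(W\setminus Z;B\setminus Z)$. The associated Hodge class $\omega$ satisfies $\partial\omega=\mathrm{cl}(\beta)$.

Apply Lemma 5.1 to $(W\setminus Z;B\setminus Z)$. Together with (F1) and $\mathrm{BH}_k(r+m,m+1)$, it shows that $\omega=\mathrm{cl}(\xi)$ for some $\xi\in H^{2r-1,r}(W\setminus Z;B\setminus Z)$. By (5.1), $\beta=\partial\xi$. Therefore $\alpha=0$.

So (II) implies (BB). It also contains the Hodge conjecture over $\overline{\mathbb Q}$. The reverse implication is M. Saito's theorem quoted in §1. ∎

### Part 2

Let $X$ be smooth projective over $k$. Pulling back to a smooth projective curve and taking the norm gives maps
$$H^{3,2}(X)\to k^*_{\mathbb Q},\qquad H^{3,2}_{\mathcal H}(X)\to\mathbb C^*_{\mathbb Q},$$
compatible with $\rho$. They send $a\cdot L$ to $a^{\deg L}$, with the degree taken on the curve. Classes that are independent in $NS(X)_{\mathbb Q}$ admit dual rational $1$-cycles over $k$. This proves the following.

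> **(N)** Suppose $\alpha\in H^{3,2}(X)$ and $\rho(\alpha)=\sum a_j\cdot\rho(L_j)$, where $a_j\in\mathbb C^*_{\mathbb Q}$ and the $L_j$ are independent in $NS(X)_{\mathbb Q}$. Then the $a_j$ lie in $k^*_{\mathbb Q}$ and are determined by $\rho(\alpha)$.

*Assume $\mathrm{BH}_k(2,2)$.* Replacing $X$ by $X\times\mathbb P^2$, we may assume $\dim X\ge2$. Let $L\in\operatorname{Pic}^0(X)$ and $a\in k^*$. Lemma 2.1, Proposition 4.2 and Lemma 4.1 give $a\cdot L=b\cdot H$ with $H$ ample. The regulator of this class is zero, so $b=1$ by (N). Thus
$$k^*\cdot\operatorname{Pic}^0(X)=0\quad\text{in }H^{3,2}(X). \tag{5.2}$$
Now let $\rho(\alpha)=0$. By Lemma 4.1, $\alpha=\sum a_j\cdot[Y_j]$. By (5.2) we can rewrite this sum with the $Y_j$ independent in $NS(X)_{\mathbb Q}$. Then (N) gives $a_j=1$ for all $j$, so $\alpha=0$.

*Conversely, assume that $\rho$ is injective.* Write a given smooth variety as $U=X\setminus Y$, with $X$ smooth projective and $Y=\bigcup Y_j$ a divisor. Let $\omega\in\mathrm{Hdg}^{2,2}(U)$. With $\Sigma=\operatorname{Sing}Y$, there is an exact sequence
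$$0\to H^3_Y(X)(2)\to H^1(Y\setminus\Sigma)(1)\to H^4_\Sigma(X)(2),$$
whose last map sends $d\log h$ to $\operatorname{div}h$. By (F2) and (F3), $\partial\omega=\mathrm{cl}(\beta)$ for a cocycle $\beta$ on $Y$.

Lift $\omega$ to $\widetilde\omega\in H^{2,2}_{\mathcal H}(U)$. By (2.1),
$$\rho(\beta)-\partial\widetilde\omega\in\operatorname{Ext}^1(\mathbb Q,H^2_Y(X)(2))=\bigoplus_j\mathbb C^*_{\mathbb Q}.$$
Hence $\rho[\beta]=\sum a_j\cdot\rho[Y_j]$. By Lemma 2.1 we can rewrite this sum using only components that are independent in $NS(X)_{\mathbb Q}$. Then $a_j\in k^*_{\mathbb Q}$ by (N).

Injectivity now gives $\beta-\sum(Y_j,a_j)=\partial\xi$ with $\xi\in H^{2,2}(U)$. The Hodge class $\omega-\mathrm{cl}(\xi)$ has zero boundary. It therefore lies in the image of $H^2(X)(2)$, which has weight $-2$. So it is zero. ∎

## 6. Proof of Theorem D

Assume (MM), and let $\mathcal M$ be the heart. We use homological indexing: $H_b(U)\in\mathcal M$ is the $b$-th homology object of $M(U)$, and there are truncation triangles
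$$\tau_{\ge b}M\to M\to\tau_{<b}M\to .$$

Since $R$ is exact and faithful on $\mathcal M$, objects of $\mathcal M$ have finite length. Vanishing and surjectivity can be tested on Betti homology.

Let $P$ be smooth projective. The object $H_w(P)$ is semisimple: a subobject has a retraction as a Hodge structure, by polarizability, and this retraction lifts by fullness. Hard Lefschetz and Deligne's decomposition criterion [De] give
$$M(P)\cong\bigoplus_w H_w(P)[w];$$
compare [Be3].

Let $\mathcal M_n\subset\mathcal M$ be the Serre subcategory generated by the objects $H_w(P)(c)$, with $P$ smooth projective, $w,c\ge0$ and $w+c\le n$. Then $\mathcal M_n(1)\subset\mathcal M_{n+1}$, and $\mathbb Q(n)\in\mathcal M_n$ for $n\ge0$. The use of such a filtration at the generic point is in the spirit of [Be2].

**Lemma 6.1.** *If $U$ is smooth, then $H_b(U)\in\mathcal M_b$. If $U'\subset U$ is dense and open, then $H_b(U,U')\in\mathcal M_{b-1}$.*

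*Proof.* Use induction on $\dim U$. Stratifying $U\setminus U'$ shows that the cone of $M(U')\to M(U)$ is a successive extension of motives $M(Z)(c)[2c]$, with $Z$ smooth of codimension $c\ge1$. The $b$-th homology of such a motive is $H_{b-2c}(Z)(c)$, which lies in $\mathcal M_{b-c}$. This proves the second assertion.

For the first, take a smooth projective compactification $P$ and use the exact sequence $H_{b+1}(P,U)\to H_b(U)\to H_b(P)$. ∎

Below, $\varinjlim_U$ runs over the dense affine open subsets of an arbitrary smooth complex variety $V$.

**Lemma 6.2.** *If $N\in\mathcal M_n$ and $j>n$, then $\varinjlim_U\operatorname{Hom}(M(U),N[j])=0$.*

*Proof.* We may assume $N$ is simple. It is then a direct summand of some $H_w(P)(c)$ with $w+c\le n$. So $N[w+c]$ is a direct summand of $M(Y)$, where $Y=P\times\mathbb G_m^{\,c}$.

The group $\varinjlim_U\operatorname{Hom}(M(U),M(Y)[s])$ is the $s$-th cohomology of the generic stalk of the Suslin complex of $Y$ [MVW, Lecture 14]. It vanishes for $s>0$, because that complex lies in nonpositive cohomological degrees. Take $s=j-w-c$. ∎

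The main step is that the same vanishing holds for each homology object separately.

**Proposition 6.3.** *If $N\in\mathcal M_n$ and $a+b>n$, then*
$$\varinjlim_U\operatorname{Hom}(H_b(U),N[a])=0 .$$

*Proof.* We use induction on $b$, for all $V,N,n,a$ at once. The statement is trivial for $b<0$. The induction hypothesis gives
$$
\varinjlim_U\operatorname{Hom}(\tau_{<b}M(U),N[j])=0\qquad(j>n). \tag{6.1}
$$
By Lemma 6.2, the same vanishing then holds for $\tau_{\ge b}M(U)$. Consider the exact sequence
$$
\operatorname{Hom}\big((\tau_{>b}M(U))[1],N[a+b]\big)\to\operatorname{Hom}(H_b(U),N[a])\to\operatorname{Hom}\big(\tau_{\ge b}M(U),N[a+b]\big).
$$
The last term vanishes in the limit. The first term vanishes if $a\le1$, by the t-structure axioms. It also vanishes if $\dim V\le b$, since an affine variety has no homology above its dimension. So the proposition holds in these two cases.

Now let $U$ be affine of dimension greater than $b$, and let $e\colon H_b(U)\to N[a]$ be a morphism. By the affine Lefschetz theorem, a general linear section $T\subset U$ of dimension $b$ is smooth and $H_b(T)\to H_b(U)$ is surjective. Apply the case $\dim V\le b$ to the components of $T$. It gives a dense open set $T'\subset T$ such that $e$ vanishes on $H_b(T')$.

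Let $I$ and $K$ be the image and kernel of $H_b(T')\to H_b(U)$. The object $H_b(U)/I$ is a subquotient of $H_b(T,T')$. So Lemma 6.1 gives
$$H_b(U)/I\in\mathcal M_{b-1},\qquad K\in\mathcal M_b .$$

By the case $a=0$, there is a dense open set $U'\subset U$ such that $H_b(U')\to H_b(U)$ lands in $I$. The obstruction to lifting this map to $H_b(T')$ lies in $\operatorname{Hom}(H_b(U'),K[1])$. By the case $a=1$, it vanishes after shrinking $U'$. Then $H_b(U')\to H_b(U)$ factors through $H_b(T')$, so $e$ vanishes on $H_b(U')$. ∎

**End of the proof.** Let $0\ne\omega\in\mathrm{Hdg}^{i,r}(V)$. The weights of $H^i(V)$ lie in $[0,2i]$, so $0\le r\le i$. By fullness, $\omega$ is the realization of a morphism $H_i(V)\to\mathbb Q(r)$ in $\mathcal M$. For each dense open $U\subset V$ we obtain a morphism
$$\tau_{\ge i}M(U)\to H_i(U)[i]\to\mathbb Q(r)[i].$$
The obstruction to extending it to $M(U)$ lies in
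$$\operatorname{Hom}\big(\tau_{<i}M(U),\mathbb Q(r)[i+1]\big),$$
and it is compatible with shrinking $U$. Proposition 6.3 gives (6.1) for every $b$. Since $\mathbb Q(r)\in\mathcal M_r$ and $i+1>r$, the obstruction vanishes for small $U$. An extension is an element of $H^{i,r}(U)$ whose cycle class is $\omega|_U$. ∎

## References

Statement numbers refer to the arXiv version when one is listed.

- [ADØ] A. Asok, A. Dubouloz, P. A. Østvær, *Geometric models for algebraic suspensions*, Int. Math. Res. Not. (2023).
- [AK1] D. Arapura, M. Kumar, *Beilinson–Hodge cycles on semiabelian varieties*, arXiv:0808.2990.
- [AK2] D. Arapura, M. Kumar, *Beilinson–Tate cycles on semiabelian varieties*, arXiv:0909.2670.
- [Ar] D. Arapura, *An abelian category of motivic sheaves*, arXiv:0801.0261.
- [AS] M. Asakura, S. Saito, *On Beilinson's Hodge and Tate conjectures for open complete intersections*, arXiv:math/0203148.
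- [Be1] A. Beilinson, *Notes on absolute Hodge cohomology*, Contemp. Math. 55 (1986), 35–68.
- [Be2] A. Beilinson, *Remarks on n-motives and correspondences at the generic point*, in *Motives, Polylogarithms and Hodge Theory I*, International Press, 2002.
- [Be3] A. Beilinson, *Remarks on Grothendieck's standard conjectures*, arXiv:1006.1116.
- [Bl1] S. Bloch, *Algebraic K-theory and classfield theory for arithmetic surfaces*, Ann. of Math. 114 (1981).
- [Bl2] S. Bloch, *Algebraic cycles and the Beilinson conjectures*, Contemp. Math. 58 (1986).
- [Ch] A. Chatzistamatiou, *On the Beilinson–Hodge conjecture for $H^2$ and rational varieties*, arXiv:1104.4976.
- [De] P. Deligne, *Décompositions dans la catégorie dérivée*, in *Motives*, Proc. Sympos. Pure Math. 55, Part 1 (1994).
- [dJL] R. de Jeu, J. D. Lewis, *Beilinson's Hodge conjecture for smooth varieties*, arXiv:1104.4364.
- [Hu] A. Huber, *Realization of Voevodsky's motives*, J. Algebraic Geom. 9 (2000); corrigendum, 13 (2004).
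- [Ja] U. Jannsen, *Mixed Motives and Algebraic K-Theory*, Lecture Notes in Math. 1400, Springer, 1990.
- [KaL] S.-J. Kang, J. D. Lewis, *Beilinson's Hodge conjecture for $K_1$ revisited*, arXiv:0801.3236.
- [KL] M. Kerr, J. D. Lewis, *The Abel–Jacobi map for higher Chow groups, II*, Invent. Math. 170 (2007); arXiv:math/0611333.
- [Le] M. Levine, *Bloch's higher Chow groups revisited*, Astérisque 226 (1994).
- [MVW] C. Mazza, V. Voevodsky, C. Weibel, *Lecture Notes on Motivic Cohomology*, Clay Math. Monographs 2, 2006.
- [Sa] M. Saito, *Hodge-type conjecture for higher Chow groups*, arXiv:math/0201113.
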